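\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newcommand{\A}{\mathbf{A}}
\newcommand{\NA}{N\!\mathbf{A}}
\newcommand{\sSets}{\mathbf{sSets}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator*{\holim}{holim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{propositiona}[theorema]{Proposition}
\newtheorem{corollarya}[theorema]{Corollary}

\begin{document}

\title{Fibrations determined by their fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

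\begin{abstract}
We prove that every Kan complex is the base of a univalent fibration. In particular, every connected space is the classifying space of the monoid of self-equivalences of some space. The corresponding statement for left fibrations over $\infty$-categories is false. We also construct a simply connected space $X$ with an action of an alternating group, such that the map from $X$ to the homotopy colimit of this action is a homotopy localization. Hence a localization of a simply connected space need not be simply connected, or even nilpotent. This answers a question of Dror Farjoun.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $G$ be a group acting on a simplicial set $X$. The homotopy colimit $X_{hG}$ maps to $BG$ with homotopy fiber $X$, and this construction identifies the homotopy theory of $G$-spaces with that of Kan fibrations over $BG$ \cite{ddk}. Heuts and Moerdijk \cite{hm} obtain this as a special case of a Quillen equivalence
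\begin{equation*}
h_!: \sSets^{\A} \longrightarrow \sSets/\NA
\end{equation*}
between diagrams on a small category $\A$ and left fibrations over its nerve. More generally, left fibrations over an $\infty$-category correspond to functors into the $\infty$-category $\mathcal{S}$ of spaces \cite{htt}. In all of these results the base is given in advance. In this paper we forget the base and ask to what extent a fibration can be reconstructed from the homotopy type of its fiber. We consider two ways of making this precise.

The first concerns the universal fibration. A Kan fibration over $B$ is \emph{univalent} \cite{kl} if, for any two vertices of $B$, transport is a weak equivalence from the space of paths between them to the space of weak equivalences between their fibers. Write $\Aut(X)$ for the simplicial monoid of self-equivalences of a Kan complex $X$. If $B$ is connected, a fibration over $B$ with fiber $X$ is univalent precisely when its classifying map $B \rightarrow B\Aut(X)$ is a weak equivalence. The whole fibration is then determined by $X$. We show that this puts no restriction on the base.

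\begin{theorema}
\label{thm:A}
Every Kan complex is the base of a univalent Kan fibration with acyclic fibers. In particular, every connected space is weakly equivalent to $B\Aut(X)$ for some space $X$.
\end{theorema}

Thus every loop space, with its multiplication, is the space of all symmetries of a single homotopy type. For the proof we refine the Kan--Thurston theorem to an acyclic map $B\Gamma \rightarrow B$ in which $\Gamma$ is the full automorphism group of the kernel of $\Gamma \rightarrow \pi_1B$. We then show that any such map is univalent.

Over an $\infty$-category even a much weaker statement fails. Call a functor of $\infty$-categories \emph{faithful} if it maps each mapping space by a weak equivalence onto a union of components. Call a left fibration faithful if the corresponding functor to $\mathcal{S}$ is.

\begin{propositiona}
\label{prop:B}
There is an $\infty$-category with four objects, whose mapping spaces are equivalent to finite groupoids, over which no left fibration is faithful. There is no faithful functor from the $\infty$-category of small $\infty$-categories to $\mathcal{S}$.
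\end{propositiona}

The second way is to ask that the total space be a localization of the fiber. Recall that for a map $f$ of spaces, a space $Z$ is \emph{$f$-local} if $\Map(f,Z)$ is a weak equivalence. Every space $X$ has a universal map $X \rightarrow L_fX$ to an $f$-local space, namely its fibrant replacement in the left Bousfield localization of $\sSets$ at $f$ \cite{farjoun}. Up to a set-theoretic condition, these localizations are exactly the homotopy theories of small categories in which the relative form of Quillen's Theorem A holds \cite{cisinski}. A basic question about them, due to Dror Farjoun, is whether $L_fX$ is simply connected whenever $X$ is; see \cite{casacuberta,tai}. The answer is negative.

\begin{theorema}
\label{thm:C}
Let $G$ be the alternating group $A_m$, with $m \geq 5$. There is a $2$-connected $G$-space $X$ such that the inclusion of the fiber $f: X \rightarrow Y = X_{hG}$ induces a weak equivalence
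\begin{equation*}
f^*: \Map(Y,Y) \longrightarrow \Map(X,Y).
\end{equation*}
Consequently $L_fX \simeq Y$ and $\pi_1(L_fX) \cong A_m$.
\end{theorema}

It follows that localizations do not preserve nilpotent spaces, and that the universal cover of an $f$-local space need not be $f$-local. The space $X$ is the $2$-completed classifying space of an explicit finite solvable group. It has very few self-maps, and we twist the action of $G$ by the spin double cover so that it has no homotopy fixed points. Assuming higher connectivity does not help:

\begin{corollarya}
\label{cor:D}
For each $m \geq 5$ there is a single map $g$ with the following property. For every $n$ there is an $n$-connected space $X_n$, with finite homotopy groups, such that $\pi_1(L_gX_n) \cong A_m$.
\end{corollarya}

Theorem \ref{thm:A} is a homotopy coherent, unpointed form of Kahn's problem of realizing groups by homotopy classes of self-equivalences \cite{kahn}. We recall this form being asked on MathOverflow by D. Christensen. Costoya and Viruel \cite{cv} realize every finite group as $\pi_0\Aut(X)$, with $X$ simply connected. For aspherical $B$, Theorem \ref{thm:A} follows from the fact that every group is the outer automorphism group of a simple group \cite{dgg}. We know of no earlier result for general $B$. Our fibers are instances of Dror's acyclic spaces \cite{dror} and have large fundamental groups. We therefore do not settle the rational realization problem for simply connected fibers studied in \cite{ls}.

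Concerning Theorem \ref{thm:C}, Tai \cite{tai} showed that a localization of a simply connected space has perfect fundamental group, so that $A_5$ is the smallest group that could occur. Our method for computing mapping spaces comes from the work of Dwyer and Zabrodsky \cite{dz}, Jackowski, McClure and Oliver \cite{jmo}, and Broto, Levi and Oliver \cite{blo}. The use of connected covers in Corollary \ref{cor:D} follows an idea of Neisendorfer \cite{neisendorfer}. We do not know whether every perfect group occurs, or whether $X$ can be a finite complex.

\section{Review of fibrations, acyclic spaces and completions}
\label{sec:review}

We collect the known facts on which the proofs rely. A space is a simplicial set. Mapping spaces, fibers and spaces of sections are always taken in the derived sense.

\subsection{Homotopy colimits}
\label{subsec:hocolim}
For a diagram $F$ on $\A$ and a space $Z$ there is a natural weak equivalence
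\begin{equation*}
\Map(h_!F,Z) \simeq \holim_{a \in \A^{\mathrm{op}}} \Map(F(a),Z);
\end{equation*}
see \cite{bk}. For a group $G$ it reads $\Map(X_{hG},Z) \simeq \Map(X,Z)^{hG}$, where $W^{hG}$ denotes the space of sections of $W_{hG} \rightarrow BG$. Note that $W^{hG}$ is the disjoint union of the spaces $W_i^{hG}$, with $W_i$ ranging over the $G$-invariant components of $W$.

A space $Z$ is \emph{$C$-null} if the inclusion of constant maps $Z \rightarrow \Map(C,Z)$ is a weak equivalence. If $E \rightarrow B$ is a fibration whose fibers are equivalent to $C$, and $Z$ is $C$-null, then $\Map(B,Z) \rightarrow \Map(E,Z)$ is a weak equivalence. This is Zabrodsky's lemma. It follows from the formula above by writing $E$ as the homotopy colimit of its fibers over the category of simplices of $B$.

If $X$ is a simply connected $G$-space, then $X \rightarrow X_{hG}$ is equivalent to the universal covering. So if $C$ is connected and every map $C \rightarrow X_{hG}$ is trivial on fundamental groups, covering theory gives
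\begin{equation}
\label{eq:cover}
\Map(C,X_{hG}) \simeq \Map(C,X)_{hG}.
\end{equation}

\begin{lemma}
\label{lem:gerbe}
Let $G$ act on a space $W \simeq K(\Z/2,1)$ and assume $\Hom(G,\Z/2) = 0$. If $W^{hG}$ is nonempty, then $W^{hG} \rightarrow W$ is a weak equivalence. If $G$ is finite of odd order, then $W^{hG}$ is nonempty.
\end{lemma}
\begin{proof}
The space $W_{hG}$ is the classifying space of a central extension of $G$ by $\Z/2$, and $W^{hG}$ is equivalent to the groupoid of its splittings. Two splittings differ by an element of $\Hom(G,\Z/2)$, and each has automorphism group $\Z/2 = \pi_1W$. For $G$ of odd order the extension splits.
\end{proof}

\subsection{The universal fibration}
\label{subsec:universal}
Let $X$ be a pointed connected Kan complex and $\Aut_*(X)$ its monoid of pointed self-equivalences. A fibration $Y \rightarrow B$ with fiber $X$ and connected base fits into a homotopy pullback square
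\[
\xymatrix{
Y \ar[r]\ar[d] & B\Aut_*(X) \ar[d] \\
B \ar[r] & B\Aut(X);
}
\]
see \cite{may}. The top map gives an action of $\pi_1Y$ on $\pi_1X$. The homomorphism $\pi_1X \rightarrow \pi_1Y$ is equivariant for this action and conjugation, and its kernel is central.

\subsection{Acyclic spaces and groups}
\label{subsec:acyclic}
A space is \emph{acyclic} if it has the integral homology of a point. A group is acyclic if its classifying space is, and a map is acyclic if its fibers are. Acyclic maps are closed under composition, by the Serre spectral sequence. If $C$ is acyclic and $Z$ is simply connected, the Postnikov tower of $Z$ shows that the pointed mapping space $\Map_*(C,Z)$ is contractible. We use the following two theorems.
\begin{itemize}
\item[(i)] (Kan and Thurston \cite{kt}.) For every connected Kan complex $B$ there are a group $G$ and an acyclic map $BG \rightarrow B$.
\item[(ii)] (Berrick \cite{berrick}.) A group $M$ is acyclic if it is \emph{binate}. This means that for each finitely generated subgroup $F$ there are a homomorphism $\varphi: F \rightarrow M$ and an element $u \in M$ with $u\varphi(x)u^{-1} = x\varphi(x)$ for all $x \in F$.
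\end{itemize}

\subsection{Completed classifying spaces}
Let $S$ be a finite group and write $BS^\wedge$ for the Bousfield--Kan $2$-completion of $BS$. The first two facts below are from \cite{bk}. The third rests on \cite{dz}; see Proposition 2.1 of \cite{blo} for this formulation.
\begin{itemize}
\item[(C1)] The map $BS \rightarrow BS^\wedge$ is a mod $2$ homology equivalence, and $\Map(-,BS^\wedge)$ sends mod $2$ homology equivalences to weak equivalences. The homotopy groups of $BS^\wedge$ are finite $2$-groups.
\item[(C2)] If $S$ is normal in $S'$ and $R = S'/S$ is a finite $2$-group, then $BS^\wedge \rightarrow (BS')^\wedge \rightarrow BR$ is a fiber sequence.
\item[(C3)] For a finite $2$-group $R$, the components of $\Map(BR,BS^\wedge)$ correspond bijectively to the conjugacy classes of homomorphisms $\rho: R \rightarrow S$. The natural map from $BC_S(\rho R)^\wedge$ to the component of $\rho$ is a weak equivalence, where $C_S$ denotes the centralizer.
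\end{itemize}

\begin{lemma}
\label{lem:null}
Let $F$ be a diagram on $\A$ whose values are equivalent to classifying spaces of finite $2$-groups. Then
\begin{equation*}
\Map(\NA,BS^\wedge) \longrightarrow \Map(h_!F,BS^\wedge)
\end{equation*}
is a weak equivalence onto the space of those maps which are nullhomotopic on each $F(a)$.
\end{lemma}
\begin{proof}
That space is the homotopy limit of the null components of the spaces $\Map(F(a),BS^\wedge)$. By (C3) with $\rho$ trivial, the inclusion of constant maps identifies this diagram with the constant diagram $BS^\wedge$.
\end{proof}

\section{A rigid version of the Kan--Thurston theorem}

This section contains the group theory needed for Theorem \ref{thm:A}, which is summarized in the following statement.

\begin{proposition}
\label{prop:rigid}
Let $N_0$ be a normal subgroup of a group $G$. There is a surjection $\Gamma \rightarrow G$ with acyclic kernel such that conjugation is an isomorphism $\Gamma \rightarrow \Aut(N)$, where $N$ is the preimage of $N_0$. The cardinality of $N$ can be made arbitrarily large.
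\end{proposition}

On each infinite cardinal $\lambda$ that we use, fix a uniform ultrafilter $\mathcal{U}_\lambda$, that is, one whose members all have cardinality $\lambda$. Let $L(\lambda)$ be the group of permutations of $\lambda$ whose set of fixed points belongs to $\mathcal{U}_\lambda$. It contains all permutations of finite support.

\begin{lemma}
\label{lem:ultra}
\begin{itemize}
\item[(a)] A permutation of $\lambda$ preserving $\mathcal{U}_\lambda$ lies in $L(\lambda)$.
\item[(b)] Any product of groups of the form $L(\lambda)$ is acyclic.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) is classical. Working cycle by cycle, one partitions the support of a permutation $\sigma$ into three sets $J$ with $\sigma J \cap J = \varnothing$. If $\sigma$ preserves $\mathcal{U}_\lambda$, none of these belongs to $\mathcal{U}_\lambda$, and so neither does their union.

A product of binate groups is binate, since $\varphi$ and $u$ can be chosen one coordinate at a time. So for (b) it suffices to show that $L(\lambda)$ is binate. A finitely generated subgroup $F$ is supported on a set $J \notin \mathcal{U}_\lambda$. Divide the complement of $J$ into two sets of cardinality $\lambda$. One of them is not in $\mathcal{U}_\lambda$, and using it we enlarge $J = J \times \{0\}$ to a set of the form $J \times \Z$ which is not in $\mathcal{U}_\lambda$. Let $\varphi(x)$ act as $x$ on $J \times \{k\}$ for each $k \geq 1$, and trivially elsewhere. Let $u$ lower the second coordinate by one and fix the complement of $J \times \Z$. Then $u\varphi(x)u^{-1} = x\varphi(x)$.
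\end{proof}

By a \emph{colored set} we mean a set $\Omega$ with an infinite cardinal $\lambda_x$ assigned to each $x \in \Omega$. Write $\Sigma(\Omega)$ for its group of color-preserving permutations and put
\begin{equation*}
\Omega^+ = \coprod_{x \in \Omega} \{x\} \times \lambda_x, \qquad M(\Omega) = \prod_{x \in \Omega} L(\lambda_x).
\end{equation*}
We call the sets $\{x\} \times \lambda_x$ \emph{blocks}. The group $M(\Omega)$ acts on $\Omega^+$ within the blocks, and $\Sigma(\Omega)$ acts through the first coordinate. For a subgroup $N \subseteq \Sigma(\Omega)$ define
\begin{equation*}
N^+ = M(\Omega) \rtimes N \subseteq \Sym(\Omega^+).
\end{equation*}

\begin{lemma}
\label{lem:wreath}
Let $N'$ be the normalizer of $N$ in $\Sigma(\Omega)$.
\begin{itemize}
\item[(a)] The normalizer of $N^+$ in $\Sym(\Omega^+)$ is $(N')^+$.
\item[(b)] Conjugation is an isomorphism $(N')^+ \rightarrow \Aut(N^+)$.
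\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $\sigma$ normalize $N^+$. Two distinct points lie in the same block if and only if their transposition belongs to $N^+$. So $\sigma$ permutes the blocks. It preserves their cardinalities and therefore induces an element $\bar\sigma$ of $\Sigma(\Omega)$. The elements of $N^+$ supported in the block of $x$ form the group $L(\lambda_x)$, and a subset of this block lies outside the ultrafilter if and only if it is contained in the support of such an element. Hence $\sigma$ respects the ultrafilters, and $\bar\sigma^{-1}\sigma \in M(\Omega)$ by Lemma \ref{lem:ultra}(a). Thus $\sigma$ lies in $\Sigma(\Omega)^+$. In that group the normalizer of $N^+$ is $(N')^+$, as one sees by dividing out $M(\Omega)$.

(b) Let $D = \bigoplus_x \Alt(\lambda_x)$ be the direct sum of the finitary alternating groups of the blocks. Its summands are simple and nonabelian. Its centralizer in $\Sym(\Omega^+)$ is trivial, because a permutation centralizing $D$ preserves every three-element subset of every block. The sum of the $\Alt(\lambda_x)$ over an $N$-orbit is a minimal normal subgroup of $N^+$. Any other minimal normal subgroup would centralize $D$, so there is none. Therefore $D$ is characteristic in $N^+$.

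An automorphism $\alpha$ of $N^+$ thus permutes the simple summands of $D$. Every isomorphism between infinite finitary alternating groups is induced by a bijection of the underlying sets (see Section 8.2 of \cite{dm}). So there is a unique $\sigma \in \Sym(\Omega^+)$ such that $\alpha$ agrees on $D$ with conjugation by $\sigma$. For $n \in N^+$, the permutations $\alpha(n)$ and $\sigma n\sigma^{-1}$ act in the same way on $D$ and are therefore equal. By (a), $\sigma$ lies in $(N')^+$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
We apply the construction twice. Let $\Omega_0$ consist of two copies of $G$, colored $\aleph_0$ and $\aleph_1$, with $G$ acting on both by left translation. Then $G^+$ acts on $\Omega_0^+ = U \amalg U'$, where $U = G \times \aleph_0$ and $U' = G \times \aleph_1$. Next put
\begin{equation*}
\Omega_1 = U \amalg U' \amalg (U \times U').
\end{equation*}
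Assign pairwise distinct colors to $U$, to $U'$ and to the sets
\begin{equation*}
\{\, ((g,i),(h,j)) \in U \times U' \mid g^{-1}h = k \,\} \qquad (k \in G).
\end{equation*}
This makes $G^+$ a subgroup of $\Sigma(\Omega_1)$. Define $\Gamma = (G^+)^+$, so that $N = (N_0^+)^+$. The kernel of $\Gamma \rightarrow G$ is an extension of $M(\Omega_0)$ by $M(\Omega_1)$, hence acyclic by Lemma \ref{lem:ultra}(b). Choosing large colors makes $N$ large. By Lemma \ref{lem:wreath}(b), it remains to show that every $\sigma \in \Sigma(\Omega_1)$ normalizing $N_0^+$ lies in $G^+$.

Such a $\sigma$ preserves $U$ and $U'$, and its restriction $\sigma_0$ to $\Omega_0^+$ lies in $\Sigma(\Omega_0)^+$ by Lemma \ref{lem:wreath}(a). For $(x,y) \in U \times U'$, the stabilizer of $(x,y)$ in $N_0^+$ fixes exactly two points of $\Omega_0^+$, namely $x$ and $y$. It follows that $\sigma(x,y) = (\sigma_0x,\sigma_0y)$. Let $a$ and $b$ be the permutations of the two copies of $G$ induced by $\sigma_0$. Since $\sigma$ preserves colors,
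\begin{equation*}
a(g)^{-1}b(h) = g^{-1}h \qquad \text{for all } g,h \in G.
\end{equation*}
So $a$ and $b$ are both left translation by $a(1)$, and $\sigma \in G^+$.
\end{proof}

\section{Proof of the realization theorem}

Theorem \ref{thm:A} now follows from a criterion for univalence.

\begin{lemma}
\label{lem:univalent}
Let $B\Gamma \rightarrow B$ be an acyclic map with fiber $X$ and let $N$ be the kernel of $\Gamma \rightarrow \pi_1B$. If conjugation $\Gamma \rightarrow \Aut(N)$ is an isomorphism, then the classifying map $B \rightarrow B\Aut(X)$ is a weak equivalence.
\end{lemma}
\begin{proof}
Pulling back to the universal cover $\widetilde{B}$ gives a fiber sequence $X \rightarrow BN \rightarrow \widetilde{B}$. As $X$ is acyclic, $\Map_*(X,\widetilde{B})$ is contractible. Therefore
\begin{equation}
\label{eq:discrete}
\Map_*(X,X) \simeq \Map_*(X,BN) \simeq \Hom(\pi_1X,N).
\end{equation}
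In particular the components of $\Aut_*(X)$ are contractible.

The homomorphism $\pi_1X \rightarrow N$ is surjective with central kernel, and our hypothesis implies that $N$ has trivial center. So $N$ is the quotient of $\pi_1X$ by its center, and every pointed self-equivalence of $X$ induces an automorphism of $N$. Consider the homomorphisms
\begin{equation*}
\Gamma \longrightarrow \pi_0\Aut_*(X) \longrightarrow \Aut(N).
\end{equation*}
The second is injective by \eqref{eq:discrete}. The composite is conjugation, by Section \ref{subsec:universal}, and hence bijective. So both maps are isomorphisms and $B\Gamma \rightarrow B\Aut_*(X)$ is a weak equivalence. This map is a homotopy pullback of $B \rightarrow B\Aut(X)$. Since $B\Aut(X)$ is connected, the latter map is a weak equivalence too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose first that $B$ is connected. Choose an acyclic map $BG \rightarrow B$ and apply Proposition \ref{prop:rigid} to the kernel $N_0$ of $G \rightarrow \pi_1B$. The composite $B\Gamma \rightarrow BG \rightarrow B$ satisfies the hypotheses of Lemma \ref{lem:univalent}, so a Kan fibration replacing it is univalent.

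For general $B$ we do this over each component, and must ensure that the fibers over different components are inequivalent. We saw that the fiber determines the group $N$. So it suffices to well-order the components and choose each $N$ of larger cardinality than all the previous ones.
\end{proof}

\section{The case of left fibrations}

We turn to Proposition \ref{prop:B}. The obstruction comes from the following property of mapping spaces.

\begin{lemma}
\label{lem:evaluation}
Let $C$ be an acyclic space and $R$ a connected space with a vertex $r$. A map $C \rightarrow \Map(R,Z)$ is nullhomotopic as soon as its composite with evaluation at $r$ is.
\end{lemma}
\begin{proof}
The adjoint $C \times R \rightarrow Z$ extends over the mapping cone $R'$ of the inclusion $C \times \{r\} \rightarrow C \times R$. The projection $R' \rightarrow R$ is an isomorphism on fundamental groups by van Kampen's theorem. It is an isomorphism on homology with all local coefficients because $C$ is acyclic. So it is a weak equivalence, and $C \times R \rightarrow Z$ factors up to homotopy through $R$.
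\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:B}]
Put $K = BA_5$ and let $\mathcal{C}$ be the full subcategory of $\mathrm{Fun}(\Delta^1,\mathcal{S})$ on the objects
\begin{equation*}
u = (\ast \rightarrow \ast), \quad v = (S^0 \rightarrow \ast), \quad a = (K \xrightarrow{\mathrm{id}} K), \quad b = (K \rightarrow \ast).
\end{equation*}
There are two maps $i_0,i_1: u \rightarrow v$ and an evident map $w: a \rightarrow b$. Each $i_k$, followed by $w$, induces equivalences
\begin{equation*}
\mathcal{C}(v,a) \simeq \mathcal{C}(u,a) \simeq \mathcal{C}(u,b) \simeq K.
\end{equation*}
On the other hand $\mathcal{C}(v,b) \simeq K \times K$, with $i_0$ and $i_1$ inducing the two projections.

Suppose $E: \mathcal{C} \rightarrow \mathcal{S}$ is faithful. Choose an essential map $\alpha: C \rightarrow K$ with $C$ acyclic; for instance, let $C$ be the punctured Poincar\'e sphere. By faithfulness, the composite
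\begin{equation*}
C \xrightarrow{\alpha} \mathcal{C}(u,b) \longrightarrow \Map(Eu,Eb)
\end{equation*}
is essential. The target is a product indexed by the components of $Eu$. So Lemma \ref{lem:evaluation} yields a vertex $r$ of $Eu$ such that $e\alpha$ is essential, where $e: \mathcal{C}(u,b) \rightarrow Eb$ is evaluation at $r$. Put $r_k = E(i_k)(r)$. The map $(\alpha,\ast): C \rightarrow \mathcal{C}(v,b)$ is essential after evaluation at $r_0$ and null after evaluation at $r_1$. Hence $r_0$ and $r_1$ lie in different components of $Ev$.

Write $Ev = R_0 \amalg R_1$ with $r_k \in R_k$. By faithfulness, $K \simeq \mathcal{C}(v,a)$ is equivalent to a product $K_0 \times K_1$, where $K_k$ is a component of $\Map(R_k,Ea)$. Since $A_5$ is simple, one of the $K_k$ is contractible. For this $k$, evaluation at $r_k$ is a null map $\mathcal{C}(v,a) \rightarrow Ea$. But its composite with $E(w)$ is $e$, under the equivalences above. This is a contradiction.

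Finally, $\mathrm{Fun}(\Delta^1,\mathcal{S})$ is equivalent to the full subcategory of $\infty$-categories over $\Delta^1$ spanned by the left fibrations \cite{hm,htt}. Forgetting the map to $\Delta^1$ is faithful, because spaces of functors to $\Delta^1$ are discrete. So $\mathcal{C}$ maps faithfully to the $\infty$-category of small $\infty$-categories, which gives the last assertion.
\end{proof}

\section{An extension of the alternating group}
\label{sec:group}

The rest of the paper is devoted to Theorem \ref{thm:C} and its corollary. From now on $G = A_m$ with $m \geq 5$. We write $A \subseteq G$ for the alternating group on the first four letters and $Q = \{1,t,t',tt'\}$ for its normal subgroup of order four. In this section we construct the finite groups we need.

\begin{proposition}
\label{prop:group}
There is an extension of finite groups $1 \rightarrow S \rightarrow \Gamma \rightarrow G \rightarrow 1$, in which $S = P \rtimes H$ for a $2$-group $P$ and a group $H$ of order prime to $6$, with the following properties.
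\begin{itemize}
\item[(a)] $H^1(S;\F_2) = H^2(S;\F_2) = 0$.
\item[(b)] The group $H$ embeds in $\Out(P)$ and $C_S(P)$ has order two. An endomorphism of $P$ with $H$-invariant kernel is either trivial or bijective.
\item[(c)] Let $O = N_{\Out(P)}(H)/H$, where $N_{\Out(P)}$ denotes the normalizer. Conjugation embeds $G$ in $O$. Every element of $O$ is induced by an automorphism of $\Gamma$ preserving $S$.
\item[(d)] The extension does not split over $A$.
\end{itemize}
\end{proposition}

We begin with a representation. Regard the field $W = \F_{1024}$ as a five-dimensional vector space over $\F_4$, with the nondegenerate Hermitian form $\mathrm{Tr}_{W/\F_4}(xy^{32})$. The maps
\begin{equation*}
x \longmapsto \zeta x^{4^j} \qquad (\zeta^{11} = 1,\ 0 \leq j < 5)
\end{equation*}
are linear isometries and form a nonabelian group $T$ of order $55$. Let $V$ be the $m$-fold tensor power of $W$ over $\F_4$, with the product Hermitian form $h$. The group $T$ contains no nontrivial scalars, so $H = T^m$ acts faithfully on $V$. The symmetric group $\Sigma_m$ permutes the tensor factors. Thus we obtain a group of isometries
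\begin{equation*}
K = H \rtimes G.
\end{equation*}

\begin{lemma}
\label{lem:rep}
\begin{itemize}
\item[(a)] The $\F_2[H]$-module $V$ is irreducible, with endomorphism ring $\F_4$.
\item[(b)] An $\F_2$-linear automorphism of $V$ which normalizes $H$ also normalizes $K$. It acts on $K/H = G$ as conjugation by an element of $\Sigma_m$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) For $\zeta \neq 1$, multiplication by $\zeta$ on $W$ has the five distinct eigenvalues $\zeta^{4^j}$, and $T$ permutes the eigenlines transitively. So $W$ is absolutely irreducible over $\F_4$, and hence so is $V$. Over an algebraic closure, the $\F_2[H]$-module $V$ becomes the sum of this irreducible representation and its Galois conjugate. They are not isomorphic, since $2$ is not a power of $4$ modulo $11$. So the endomorphism ring has dimension two over $\F_2$ and equals $\F_4$. Irreducibility follows from Maschke's theorem.

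(b) Let $\phi(x) = x^2$, a semilinear automorphism of $W$ normalizing $T$. The assertion is clear for elements of $H$ and $\Sigma_m$, for scalars and for $\phi^{\otimes m}$. We show that these generate the normalizer of $H$. Let $\theta$ normalize $H$. It is semilinear by (a), so after composing with $\phi^{\otimes m}$ if necessary it is linear. The group $T$ is indecomposable with trivial center, so $\theta$ permutes the factors of $T^m$, by the Krull--Remak--Schmidt theorem. Moreover $\Out(T)$ has order two and is generated by conjugation by $\phi$. After composing with an element of $H \rtimes \Sigma_m$, we may thus assume that $\theta$ acts on each factor either trivially or as $\phi$ does. The second case cannot occur, since $\zeta$ and $\zeta^2$ have different eigenvalues and $\theta$ is linear. So $\theta$ centralizes $H$ and is a scalar.
\end{proof}

Choose an orthonormal basis of $W$. It identifies $V$ with $\F_4^\Omega$, where $\Omega = \{1,\ldots,5\}^m$ and $G$ acts through its permutation action on $\Omega$. The function $q(v) = h(v,v)$ is a nondegenerate $K$-invariant quadratic form over $\F_2$. It counts the nonzero coordinates of $v$ modulo two.

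Let $Q_8$ be the quaternion group and identify $Q_8/\{\pm 1\}$ with $\F_4$. Define $P$ to be the quotient of $Q_8^\Omega$ by the group of those tuples of signs whose product is $1$. Its center $Z = \{1,z\}$ has order two and $P/Z = V$. Squaring in $P$ is given by $q$, and commutators by the polarization of $q$. The central extension $P$ is classified by $q \in H^2(V;\F_2)$, so there is the standard exact sequence
\begin{equation*}
1 \longrightarrow V \longrightarrow \Aut(P) \longrightarrow \mathrm{O}(V,q) \longrightarrow 1,
\end{equation*}
in which $V \cong \Hom(V,Z)$ is the group of inner automorphisms. In particular $\Out(P) = \mathrm{O}(V,q)$.

By the Schur--Zassenhaus theorem $H$ lifts to $\Aut(P)$, uniquely up to conjugation by $V$. Fix a lift and let $\mathcal{N}$ be its normalizer. The map $\mathcal{N} \rightarrow N_{\Out(P)}(H)$ is surjective by this uniqueness, and injective because $V^H = 0$. By Lemma \ref{lem:rep}(b) we may therefore regard $K$ as a normal subgroup of $\mathcal{N}$. In particular $K$ acts on $P$.

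Let $\widehat{G}$ be the preimage of $G \subseteq \mathrm{SO}(m)$ in $\mathrm{Spin}(m)$, and let $\hat{z}$ generate the kernel of $\widehat{G} \rightarrow G$. The double transposition $t$ is a rotation by $\pi$ in a single plane, so its lifts have square $\hat{z}$. Put $\widehat{K} = K \times_G \widehat{G} = H \rtimes \widehat{G}$ and define
\begin{equation*}
\Gamma = (P \rtimes \widehat{K})/\langle z\hat{z} \rangle.
\end{equation*}
Then $S = P \rtimes H$ is a normal subgroup of $\Gamma$ with quotient $G$, and $\Gamma/Z = V \rtimes K$.

\begin{lemma}
\label{lem:cocycle}
Let $x: A \rightarrow V$ be a $1$-cocycle and let $p \in P$ lift $x(t)$. Then $p^2 = 1$, and $p$ is fixed by the element $t$ of $K$.
\end{lemma}
\begin{proof}
Define an involution $\iota$ of $\Omega \setminus \Omega^Q$ to be $t$ on $\Omega \setminus \Omega^t$ and $t'$ on $\Omega^t \setminus \Omega^Q$. It has no fixed points. Let $V' \subseteq V$ be the subspace of $\iota$-invariant vectors vanishing on $\Omega^Q$. We first check that $x(t) \in V'$. The relation $t^2 = 1$ shows that $x(t)$ is $t$-invariant. The relation $tt' = t't$ gives
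\begin{equation*}
x(t) + t \cdot x(t') = x(t') + t' \cdot x(t),
\end{equation*}
so that $x(t)_\omega = x(t)_{t'\omega}$ for $\omega \in \Omega^t$. If $\omega \in \Omega^Q$, then its first four entries are equal and it is fixed by $A$. The map $a \mapsto x(a)_\omega$ is then a homomorphism $A \rightarrow \F_4$, hence zero.

Let $P'$ be the preimage of $V'$ in $P$. Up to a factor $z$, an element of $P'$ is represented by an $\iota$-invariant tuple in $Q_8^\Omega$ which is $1$ on $\Omega^Q$. In the square of such a tuple the signs occur in pairs. So $P'$ has exponent two and is abelian. Such a tuple is also $t$-invariant, so $P'$ is fixed by $t$ for the action of $A$ on $P$ by permutation of coordinates. The action through $K$ induces the same action on $V$. The two actions therefore differ by a cocycle $y: A \rightarrow V$ with values in the inner automorphisms. By the first paragraph $y(t) \in V'$, so $y(t)$ acts trivially on $P'$.
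\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:group}]
(a) The mod $2$ cohomology of $S/Z = V \rtimes H$ is the ring of $H$-invariants in the symmetric algebra on the $\F_2$-dual of $V$. It vanishes in degree one, so an invariant quadratic form is determined by its polarization. By Lemma \ref{lem:rep}(a), the invariant bilinear forms are the $\mathrm{Tr}_{\F_4/\F_2}(\lambda h)$ for $\lambda \in \F_4$. These are alternating only if $\lambda \in \F_2$. Hence $H^2(S/Z;\F_2)$ is spanned by $q$.

Consider the spectral sequence of the central extension $Z \rightarrow S \rightarrow S/Z$ and let $\xi$ generate $H^1(Z;\F_2)$. We have $E_2^{1,0} = E_2^{1,1} = 0$ and $d_2\xi = q$. The class $\xi^2$ transgresses to $\mathrm{Sq}^1q$ in $E_3^{3,0} = H^3(S/Z;\F_2)$. This is nonzero: on a coordinate plane $q$ restricts to $\alpha^2 + \alpha\beta + \beta^2$, and $\mathrm{Sq}^1q$ to $\alpha^2\beta + \alpha\beta^2$. So nothing survives in total degrees one and two.

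(b) The first two claims hold because $H$ acts faithfully on $V$. A nontrivial normal subgroup of $P$ contains $Z$. By irreducibility, the $H$-invariant normal subgroups are therefore $1$, $Z$ and $P$. An endomorphism with kernel $Z$ would embed $V$ in $P$. This is impossible, since an abelian subgroup of $P$ has totally isotropic image in $V$ and so has order at most $2\sqrt{|V|}$.

(c) The images of $\Gamma$ and $S$ in $\Out(P)$ are $K$ and $H$, which gives the first claim. Let $\theta \in \mathcal{N}$. It acts compatibly on $P$ and, by conjugation, on $K$. By Lemma \ref{lem:rep}(b), its action on $G$ is conjugation by an element of $\Sigma_m \subseteq \mathrm{O}(m)$, and therefore lifts to $\widehat{G}$. We obtain an automorphism of $P \rtimes \widehat{K}$ which preserves $S$ and fixes $z$ and $\hat{z}$. It descends to $\Gamma$.

(d) Suppose $s: A \rightarrow \Gamma$ is a splitting. The orders of $A$ and $H$ are coprime. So after conjugating, we may assume that the composite of $s$ with $\Gamma \rightarrow \Gamma/P = K$ is the standard inclusion. The composite with $\Gamma \rightarrow V \rtimes K$ is then of the form $a \mapsto (x(a),a)$ for a cocycle $x$. Thus $s(t) = p\hat{t}$, where $p \in P$ lifts $x(t)$ and $\hat{t} \in \widehat{G}$ lifts $t$. Lemma \ref{lem:cocycle} gives $s(t)^2 = \hat{t}^{\,2} = z$, contradicting $t^2 = 1$.
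\end{proof}

\section{A localization with nontrivial fundamental group}

Keep the notation of Proposition \ref{prop:group}. The group $G$ acts on the model $E\Gamma/S$ of $BS$, and hence on its completion. Define
\begin{equation*}
X = (E\Gamma/S)^\wedge, \qquad Y = X_{hG}.
\end{equation*}
The homotopy groups of $X$ are finite $2$-groups and its mod $2$ cohomology vanishes in degrees one and two. So $X$ is $2$-connected by the Hurewicz theorem, and $\pi_1Y = G$. Theorem \ref{thm:C} will follow from three lemmas about mapping spaces.

\begin{lemma}
\label{lem:selfmaps}
There is a weak equivalence
\begin{equation*}
\Map(X,X) \simeq X \amalg \coprod_{O} K(\Z/2,1),
\end{equation*}
in which the first summand consists of the constant maps. The map induced by an automorphism of $S$ lies in the summand indexed by its restriction to $P$.
\end{lemma}
\begin{proof}
Since $BS \simeq (BP)_{hH}$, fact (C1) gives $\Map(X,X) \simeq \Map(BP,X)^{hH}$. Every homomorphism $P \rightarrow S$ lands in $P$. So by (C3), the components of $\Map(BP,X)$ correspond to endomorphisms $\rho$ of $P$ up to conjugation by $S$. If such a component is $H$-invariant, then so is the kernel of $\rho$. In that case $\rho$ is trivial or bijective.

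By Lemma \ref{lem:null}, the trivial component contributes $\Map(BH,X)$. This is equivalent to $X$ by (C1), as $H$ has odd order. The components with $\rho$ bijective are indexed by the cosets $H\rho$ in $\Out(P)$. Such a coset is invariant under precomposition with $H$ precisely when $\rho$ normalizes $H$. Each of these components is equivalent to $BC_S(P) = K(\Z/2,1)$, and so is its space of homotopy fixed points, by Lemma \ref{lem:gerbe}.
\end{proof}

\begin{lemma}
\label{lem:nofixed}
The space $X^{hG}$ is empty.
\end{lemma}
\begin{proof}
Otherwise $X_{hA} \rightarrow BA$ has a section. Passing to threefold covers, we obtain a section $s: BQ \rightarrow X_{hQ}$ which commutes with the deck transformations. Write $\Gamma_Q$ and $\Gamma_A$ for the preimages of $Q$ and $A$ in $\Gamma$. By (C2), the map $B\Gamma_Q \simeq (BS)_{hQ} \rightarrow X_{hQ}$ is a $2$-completion. It too commutes with the deck transformations, which act on $B\Gamma_Q$, up to homotopy, as conjugation by elements of $\Gamma_A$.

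By (C3), $s$ corresponds to a homomorphism $\rho: Q \rightarrow \Gamma_Q$ splitting the projection, and every $\Gamma_A$-conjugate of $\rho(Q)$ is already a $\Gamma_Q$-conjugate. Hence the normalizer of $\rho(Q)$ in $\Gamma_A$ surjects onto $A/Q$ and contains an element of order three. This element is not in $\Gamma_Q$, whose order is prime to three. Together with $\rho(Q)$ it generates a subgroup mapping isomorphically onto $A$. This contradicts Proposition \ref{prop:group}(d).
\end{proof}

\begin{lemma}
\label{lem:BGnull}
The spaces $X$ and $Y$ are $BG$-null.
\end{lemma}
\begin{proof}
Consider a map $BG \rightarrow X$. For each $2$-subgroup $R \subseteq G$, its restriction to $BR$ corresponds to a homomorphism $\rho_R: R \rightarrow S$. We claim that these are all trivial. They are compatible with inclusions and conjugations in $G$, up to conjugation in $S$. So whether an element $x \in R$ lies in the kernel of $\rho_R$ depends only on the conjugacy class of $x$ in $G$. Call $x$ \emph{negligible} if it does. A product of negligible elements of a common $2$-subgroup is negligible.

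Let $\alpha$ be an automorphism of $Q$ of order three. It is induced by conjugation in $A$, so $\rho_Q\alpha$ is conjugate to $\rho_Q$. Iterating gives $\rho_Q\alpha^{|S|} = \rho_Q$. Since $|S|$ is prime to three, $\rho_Q$ is $\alpha$-invariant and hence trivial. So double transpositions are negligible. Every involution in $G$ is a product of disjoint double transpositions and is therefore negligible as well.

Now let $x \in G$ be any nontrivial element of $2$-power order. Each of its nontrivial cycles is a product of two permutations of the same letters, both of square one. One of these is even and the other odd, and either parity can be placed first. Hence $x = uv$ with $u^2 = v^2 = 1$ and $u$ even, so that $v$ is even too. The elements $u$ and $v$ generate a dihedral $2$-group, so $x$ is negligible. This proves the claim.

Let $\mathbf{O}$ be the category of $G$-sets of the form $G/R$, with $R$ a possibly trivial $2$-subgroup. Let $E$ be the $G$-space obtained by applying $h_!$ to the tautological diagram $G/R \mapsto G/R$. For each $2$-subgroup $R$, the fixed point set $E^R$ is the nerve of the category of objects under $G/R$, which is contractible. In particular $E$ is contractible, so $BG \simeq E_{hG}$ is the homotopy colimit over $\mathbf{O}$ of the spaces $(G/R)_{hG} \simeq BR$. By the claim and Lemma \ref{lem:null},
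\begin{equation*}
\Map(BG,X) \simeq \Map(N\mathbf{O},X).
\end{equation*}
If $R$ is a Sylow $2$-subgroup, then $E$ is $R$-equivariantly contractible, so $E/R$ is contractible. The transfer shows that $N\mathbf{O} = E/G$ has the mod $2$ homology of a point. So $X$ is $BG$-null by (C1).

A map $BG \rightarrow Y$ induces an endomorphism of the simple group $G$. If this were an automorphism, we would obtain a section of $Y \rightarrow BG$, contradicting Lemma \ref{lem:nofixed}. So it is trivial, and \eqref{eq:cover} gives $\Map(BG,Y) \simeq \Map(BG,X)_{hG} \simeq Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Proposition \ref{prop:group}(c), the action of $G$ on $\Map(X,X)$ by postcomposition freely permutes the components indexed by $O$. So \eqref{eq:cover} and Lemma \ref{lem:selfmaps} give
\begin{equation*}
\Map(X,Y) \simeq Y \amalg \coprod_{G \backslash O} K(\Z/2,1).
\end{equation*}
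Now let $G$ act on this space by precomposition. The map $f^*$ is the forgetful map
\begin{equation*}
\Map(Y,Y) \simeq \Map(X,Y)^{hG} \longrightarrow \Map(X,Y),
\end{equation*}
and we examine it over each component of the target.

The inclusion of the constant maps is equivariant for the trivial action on $Y$. Over this component $f^*$ is therefore the evaluation $\Map(BG,Y) \rightarrow Y$, which is a weak equivalence by Lemma \ref{lem:BGnull}.

Any other component is represented by an element of $O$, and hence by an automorphism of $\Gamma$ preserving $S$. This induces a self-map of $X$ which is equivariant along an automorphism of $G$, and thus a self-map of $Y$. Its restriction along $f$ lies in the given component. So this component is $G$-invariant and has a homotopy fixed point. Since $G$ is perfect, Lemma \ref{lem:gerbe} shows that $f^*$ is a weak equivalence over it.

Thus $Y$ is $f$-local. By definition $\Map(f,-)$ is a weak equivalence on every $f$-local space, so $f$ exhibits $Y$ as $L_fX$.
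\end{proof}

\section{Connected covers}

It remains to deduce Corollary \ref{cor:D}. The point is that $Y$ cannot distinguish $X$ from its connected covers.

\begin{lemma}
\label{lem:postnikov}
Let $C$ be a simply connected space with finitely many nonzero homotopy groups, all of them finite $2$-groups. Then $Y$ is $C$-null.
\end{lemma}
\begin{proof}
By \eqref{eq:cover} it suffices to show that $X$ is $C$-null. The bar construction writes $K(\Z/2,2)$ as the homotopy colimit of a diagram $[j] \mapsto B((\Z/2)^j)$ on $\mathbf{\Delta}^{\mathrm{op}}$. Each value maps to the value at $[0]$, which is a point. So every map out of the homotopy colimit is null on each value. The nerve of $\mathbf{\Delta}^{\mathrm{op}}$ is contractible, and Lemma \ref{lem:null} shows that $X$ is $K(\Z/2,2)$-null. Applying Zabrodsky's lemma to path fibrations, we find that $X$ is $K(\Z/2,k)$-null for all $k \geq 2$. The space $C$ is built from these by finitely many fibrations, so the same lemma completes the proof.
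\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Let $X_n$ be the $n$-connected cover of $X$. Since $X$ is $2$-connected, the fiber of $X_n \rightarrow X$ satisfies the hypotheses of Lemma \ref{lem:postnikov}. By Zabrodsky's lemma, $\Map(X,Y) \rightarrow \Map(X_n,Y)$ is a weak equivalence. Together with Theorem \ref{thm:C}, this shows that $Y$ is local with respect to the composite $f_n: X_n \rightarrow Y$.

Let $g$ be the coproduct of the maps $f_n$. A space is $g$-local if and only if it is $f_n$-local for every $n$. Hence each $f_n$ exhibits $Y$ as $L_gX_n$, and $\pi_1(L_gX_n) \cong A_m$.
\end{proof}

\end{document}
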